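\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bN}{{\mathbf{N}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\bV}{{\mathbf{V}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand\CF{\operatorname{CF}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\IBr{\operatorname{IBr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\st{\operatorname{st}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
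\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{abs}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Character rings of finite reductive groups]{On the character ring
and the character table of a finite reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula which recovers every character of a finite reductive
group from its generalised Gelfand--Graev models. It holds in every
characteristic~$p$, for any centre, and also for disconnected groups. For
good $p$ it yields a $\Z$-basis of the whole character ring, indexed by
the nilpotent orbits and the $p$-modular Brauer characters of their
centralisers. The character table is thereby determined by the class
structure and the values of generalised Gelfand--Graev characters, with no
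use of almost characters. This applies, for example, to the spin groups,
and to almost simple groups whose socle has index prime to~$p$. The formula
is proved by computing an Euler characteristic on the building in two ways.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

Throughout, $\bG$ is a reductive algebraic group over $\overline{\F}_p$,
defined over $\F_q$ with Frobenius map~$F$, and $G=\bG^F$. Neither $\bG$
nor its centre is required to be connected. Our concern is the character
table of~$G$.

For connected $\bG$, the characters $R_{\bT,\theta}^\bG$ of Deligne and
Lusztig \cite{DL} usually span only part of the space of class functions.
One has to supply the remaining functions and relate them to $\Irr(G)$. In
Lusztig's programme they come from character sheaves; see \cite{GM},
\cite{Lu26}. If the centre is connected, Shoji \cite{Sh95} identifies
them with almost characters up to roots of unity, which are then found case
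by case. Building on work of Hetz \cite{Het} and others, Geck \cite{Ge24}
has carried this through for the adjoint groups $E_6(q)$ and
${^2\!E}_6(q)$ with $q$ even. He also explains why a disconnected centre
is a serious obstacle. For such a centre there are results in type $A$
\cite{Bo}, \cite{Sh06} and for symplectic and orthogonal groups \cite{Wa},
mostly for large~$q$. I know of no published solution for the spin groups,
or for almost simple groups in general.

We shall take the remaining functions from another source and describe the
lattice $R(G)$ of generalised characters itself. The irreducible characters
are its vectors of norm~$1$ and positive degree, so there is nothing left
to normalise. We define a finite $G$-set $\Omega$ of ``critical pairs''.
Each $\omega\in\Omega$ gives a linear character of a unipotent subgroup,
and its stabiliser $N_\omega$ has a finite reductive quotient $C_\omega$.
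If $f$ is the character of a $G$-module, let $f_\omega$ be the character of
$N_\omega$ on the corresponding eigenspace. Our main result,
Theorem~\ref{main}, is the identity
\[ Df=\sum_{\omega\in\Omega/G}\Ind_{N_\omega}^G(\st_\omega\cdot f_\omega).\]
Here, up to signs, $D$ is Alvis--Curtis duality and $\st_\omega$ is the
Steinberg character of $C_\omega$. There is no assumption on $p$, $q$ or
$\bG$. Since $D$ is an involution, the characters induced in this way span
$R(G)$ over~$\Z$, even in bad characteristic.

If $p$ is good and prime to $|\bG/\bG^\circ|$, then $\Omega/G$ is the set
of nilpotent orbits and we obtain an isomorphism (Theorem~\ref{basis})
\[ R(G)\;\cong\;\bigoplus_{\omega\in\Omega/G}\Z\IBr_p(C_\omega).\]
In other words, a generalised character of $G$ amounts to an arbitrary
choice of the reductions modulo $p$ of its generalised Gelfand--Graev
models. This leads to generators of $R(G)$ with explicit values. Like the
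$R_{\bT,\theta}^\bG$, they come in boundedly many families indexed by
linear characters~$\theta$, and they determine the character table
(Theorem~\ref{table}).

Generalised Gelfand--Graev characters, and their twists by characters of
$C_\omega$, are due to Kawanaka \cite{Ka85}, \cite{Ka87}. Brunat, Dudas and
Taylor \cite{BDT} used the twists to separate unipotent characters, and
our formula for their values is of the same kind as theirs. On unipotent
elements of connected groups in good characteristic, the above identity is
equivalent to an orthogonality relation which was obtained from the theory
of character sheaves; see \cite{Lu92}, \cite{DLM}, \cite{Ta}. Kawanaka's
conjecture on a $\Z$-basis for the \textit{unipotently supported}
generalised characters was established, under hypotheses on $\bG$ and by
case analysis, in \cite{GH}, \cite{Ta}. Both statements come out here
uniformly, without character sheaves (Corollary~\ref{kawa}). In bad
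characteristic, the search for suitable generalised Gelfand--Graev
characters was begun in \cite{Ge21}.

The proof uses Kempf's theory of instability \cite{Ke}, whose relevance to
nilpotent orbits is shown in \cite{Pr}, \cite{CP}. Two ideas are borrowed
from $p$-adic groups: alternating sums of idempotents over a building
\cite{MS}, \cite{BKV}, and moving along destabilising directions \cite{MP}.
The identity can be seen as an exact finite counterpart of the local
character expansion \cite{MW}, and the isomorphism as a counterpart of the
Lusztig--Vogan bijection \cite{Be}.

Section~\ref{sec2} fixes notation for the building and the duality.
Critical pairs are introduced in Section~\ref{sec3}, and the identity is
proved in Section~\ref{sec4}. Good characteristic is treated in
Section~\ref{sec5}, and the character table in Section~\ref{sec6}.

Two limitations should be stated. In bad characteristic we obtain
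generators of $R(G)$ but not their values, so we do not obtain character
tables there. In good characteristic, the last step is a finite search in
an explicit lattice; we do not give a closed formula for the individual
irreducible characters.

\section{Preliminaries} \label{sec2}

Algebraic groups are written in bold, and the same letter in ordinary type
denotes the group of $F$-fixed points. Class functions on $G$ form the
space $\CF(G)$; we extend them linearly to $\C G$. For a subgroup
$U\subseteq G$ we set $e_U=|U|^{-1}\sum_{u\in U}u$.

\begin{exmp} \label{almost} Allowing disconnected groups takes care of
automorphisms. Let $X$ be almost simple with socle $S=\bH(\F_q)/Z$, where
$\bH$ is simple and simply connected. Suppose that $X$ is generated by
inner, diagonal, field and ordinary graph automorphisms. Let $\bG^\circ$ be
the restriction of scalars of $\bH$ to $\F_p$. All these automorphisms then
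become automorphisms of the algebraic group $\bG^\circ$, defined over
$\F_p$. Write $X=SE$ with $E$ a subgroup, and put $\bG=\bG^\circ\rtimes E$.
Then $X$ is a quotient of $G$. If $p\nmid|X:S|$, we can choose $E$ of order
prime to~$p$, by the Frattini argument and the Schur--Zassenhaus theorem.
\end{exmp}

\begin{abs} \label{build} {\bf The building}. Let $\bP$ be an $F$-stable
parabolic subgroup of $\bG^\circ$ with unipotent radical $\bU_\bP$. Let
$Y_\bP$ be the real vector space spanned by the cocharacters, defined over
$\F_q$, of the centre of $\bP/\bU_\bP$. The choice of an $F$-stable Levi
complement turns each $x\in Y_\bP$ into a real cocharacter of $\bG^\circ$,
which we call a representative of~$x$. The weights of
$\operatorname{Lie}(\bU_\bP)$ are linear forms on $Y_\bP$. Let $Y_\bP^+$ be
the open cone on which they are all positive. The vectorial building is
\[ \cB=\cB(\bG)=\bigsqcup_\bP Y_\bP^+ .\]
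It is the union of finitely many apartments, the real cocharacter spaces of
the maximal split tori, and any two points lie in a common apartment.

Fix a positive definite rational quadratic form on cocharacters, invariant
under $\bG$ and under the Galois group. It gives an inner product
$(\;,\;)$ on each apartment and makes $\cB$ a Euclidean building, on which
$G$ acts by isometries. In particular, geodesics are unique and depend
continuously on their end points. The building of an $F$-stable reductive
subgroup embeds isometrically in~$\cB$.

For $x\in Y_\bP^+$ we write $\bP_x=\bP$, $\bU_x=\bU_\bP$ and
$\bL_x=\bP/\bU_\bP$. The stabiliser $\bG_x$ of $x$ in $\bG$ is the
semidirect product of $\bU_x$ with the centraliser of a representative
of~$x$.
\end{abs}

\begin{abs} \label{filt} {\bf Filtrations}. For $x\in\cB$ and $r>0$, let
$\bU_{x,\geq r}$ be generated by the root subgroups $\bU_\alpha$ with
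$\alpha(x)\geq r$, and define $\bU_{x,>r}$ similarly. These are $F$-stable
normal subgroups of $\bG_x$, independent of the representative. The
quotient
\[ \bV_x:=\bU_{x,\geq1}/\bU_{x,>1}\]
is a vector space on which $\bG_x/\bU_x$ acts linearly; it is isomorphic to
the weight $1$ space of $x$ on the Lie algebra. Fix a non-trivial character
$\psi\colon\F_q\rightarrow\C^\times$. For $\xi\in V_x^*$ we inflate
$\psi\circ\xi$ to a linear character $\psi_{x,\xi}$ of $U_{x,\geq1}$, and
we denote its idempotent by $e_{x,\xi}$.

The cones $Y_\bP^+$ with $x$ in their closure are those with
$\bP\subseteq\bP_x$. So the space of directions at $x$ is
$\cB_x:=\cB(\bL_x)$: for $\mu\in\cB_x$ and small $\varepsilon>0$, we have a
point $x+\varepsilon\mu\in\cB$. Let $\bV_{x,\mu}\subseteq\bV_x$ be the sum
of the weight spaces on which $\mu$ is positive. Then
$\bU_{x+\varepsilon\mu,>1}$ is the preimage of $\bV_{x,\mu}$ in
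$\bU_{x,\geq1}$. Hence
\begin{equation*}
e_{U_{x+\varepsilon\mu,>1}}=\sum_{\xi\in V_x^*,\ \xi(\bV_{x,\mu})=0}
e_{x,\xi}. \tag{a}
\end{equation*}
\end{abs}

\begin{abs} \label{dual} {\bf Duality}. We write $\chi_c$ for the Euler
characteristic with compact supports of a semialgebraic set. It is
additive, satisfies Fubini's theorem, and equals $(-1)^d$ on a non-empty
relatively open convex polyhedron of dimension~$d$. For $f\in\CF(G)$ and
$g\in G$ we set
\[ (Df)(g):=\sum_\bP(-1)^{\dim Y_\bP^g}f(g\,e_{U_\bP}),\]
where $\bP$ runs over the $F$-stable parabolic subgroups of $\bG^\circ$
normalised by~$g$. Since $(-1)^{\dim Y_\bP^g}=(-1)^{\dim Y_\bP}\det(g,Y_\bP)$,
the operator $D$ preserves $R(G)$. On each coset of $G^\circ$ it agrees, up
to a constant sign, with Alvis--Curtis duality. So $D^2=1$; see
\cite[Chap.~7]{DM20} and, for disconnected groups, \cite[\S3]{DM94}. We put
\[ \st_G:=D(1_G)\in R(G), \qquad\mbox{so that}\qquad
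\st_G(g)=\chi_c(\cB^g).\]
For connected $\bG$, this is the Steinberg character up to sign.
\end{abs}

Let $s\in G$ be semisimple and $\bH=C_\bG(s)$. We recall from
\cite[\S1]{DM94} that $\bH$ is reductive, that the unipotent elements of
$\bH\cap\bG^\circ$ lie in $\bH^\circ$, and that the centraliser in
$\bG^\circ$ of a maximal torus of $\bH^\circ$ is a maximal torus.

\begin{lem} \label{fixed} We have $\cB^s=\cB(\bH)$. For $x\in\cB^s$, the
objects attached to $x$ in $\bH$ are $\bU_{x,\geq r}^s$, $\bV_x^s$ and
$(\bL_x^s)^\circ$. If $p\nmid|\bG/\bG^\circ|$, then $\st_G$ vanishes on
non-semisimple elements and $\st_G(s)=\pm|H|_p$.
\end{lem}

\begin{proof} Let $x\in\cB^s$. The $p$-group $U_x$ acts transitively on the
$F$-stable Levi complements of $\bP_x$, and $s$ has order prime to~$p$. By
Glauberman's lemma \cite[13.8]{Is}, $s$ fixes one of them. The
corresponding representative of $x$ is fixed by $s$, so $x\in\cB(\bH)$. The
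converse is clear. The second assertion follows on taking weight spaces,
since fixed points of $s$ commute with taking quotients of unipotent
groups. Finally, let $p\nmid|\bG/\bG^\circ|$ and let $u\in H$ be unipotent.
Then $u\in\bH^\circ$ and $\cB^{su}=\cB(\bH)^u$, so
$\st_G(su)=\st_{H^\circ}(u)$. This is $0$ for $u\neq1$ and $\pm|H|_p$ for
$u=1$.
\end{proof}

\section{On critical pairs} \label{sec3}

\begin{abs} \label{crit} Let $x\neq0$ be a rational point of $\cB$. It is
central in $\bL_x$, so $\mu\mapsto(x,\mu)$ is a function on $\cB_x$ which
is linear on each apartment. A positive multiple of this function comes
from a character of $\bL_x$. Let $\bM_x$ be the identity component of its
kernel. Then $\bM_x$ is normal in $\bG_x/\bU_x$, and
$\cB(\bM_x)=\{\mu\in\cB_x\mid(x,\mu)=0\}$.

We call $\omega=(x,\xi)$ a \textit{critical pair} if either $x=0$ and
$\xi=0$, or
\begin{center}
$x\neq0$ is rational, $\;0\neq\xi\in V_x^*\;$ and the orbit $\bM_x\xi$ is
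closed in $\bV_x^*$.
\end{center}
Let $\Omega=\Omega(\bG)$ be the set of critical pairs. For
$\omega=(x,\xi)\in\Omega$ we put $\bU_\omega=\bU_x$,
$\psi_\omega=\psi_{x,\xi}$ and $e_\omega=e_{x,\xi}$. Let $\bN_\omega$ be
the stabiliser of $\xi$ in $\bG_x$, and $\bC_\omega=\bN_\omega/\bU_\omega$.
A representative of $x$ gives a splitting
$\bN_\omega=\bU_\omega\rtimes\bC_\omega$. For $\omega=(0,0)$ we have
$\bN_\omega=\bC_\omega=\bG$.

If $x\neq0$, some homogeneous $\bM_x$-invariant polynomial of positive
degree is non-zero at~$\xi$. Since $\bL_x$ is the product of $\bM_x$ and a
one-dimensional torus acting by non-trivial scalars, it follows that
$\bC_\omega^\circ\subseteq\bM_x$. The stabiliser of a point with a closed
orbit is reductive \cite{Ri}. So $\bC_\omega$ is always reductive, and we
write $\st_\omega$ for $\st_{C_\omega}$, inflated to $N_\omega$.
\end{abs}

\begin{abs} \label{kempf} We need two results from invariant theory. Let a
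connected reductive group $\bM$ act linearly on a vector space, everything
being defined over $\F_q$, and let $\xi$ be an $F$-fixed vector.

(a) (Kempf \cite[3.4, 4.2]{Ke}.) Let $\bS$ be a closed subset, stable under
$\bM$ and $F$, which meets $\overline{\bM\xi}$ and does not contain~$\xi$.
Then there is a cocharacter $\mu_0$ over $\F_q$ with
$\lim_{t\rightarrow0}\mu_0(t)\xi\in\bS$, which is optimal with respect to
the given norm. The ray of $\cB(\bM)$ defined by $\mu_0$ is unique. It is
therefore fixed by every automorphism which preserves all the data.

(b) (Bate--Martin--R\"ohrle--Tange \cite[3.1, 3.3]{BMRT}.) Let $\mu$ be a
cocharacter over $\F_q$ such that $\lim_{t\rightarrow0}\mu(t)\xi$ exists
and lies in $\bM\xi$. Then the limit equals $u\xi$ for some $u\in U_\mu$.
Thus $u^{-1}\mu u$ fixes $\xi$ and represents the same point of $\cB(\bM)$
as~$\mu$.
\end{abs}

For any rational $x\in\cB$ and any $\xi\in V_x^*$, we consider
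\[ \cK(x,\xi)=\{\mu\in\cB_x\mid\xi(\bV_{x,\mu})=0\},\qquad
\cZ(x,\xi)=\{\mu\in\cK(x,\xi)\mid(x,\mu)\geq0\}.\]
In an apartment, $\cK(x,\xi)$ is given by the inequalities
$\beta(\mu)\leq0$, where $\beta$ runs over the weights of $\bV_x$ on whose
weight space $\xi$ is non-zero. So both sets are closed and convex, and are
finite unions of rational polyhedral cones. A cocharacter $\mu$ lies in
$\cK(x,\xi)$ precisely when $\lim_{t\rightarrow0}\mu(t)\xi$ exists.

\begin{lem} \label{polar} If $\omega=(x,\xi)$ is critical, then
$\cZ(x,\xi)=\cB(\bC_\omega)$. The set $\Omega$ is finite.
\end{lem}

\begin{proof} The first assertion is clear for $x=0$, so let $x\neq0$. We
claim that $(x,\mu)\leq0$ for all $\mu\in\cK(x,\xi)$. Otherwise this fails
for some rational $\mu$. Choose $c>0$ with $\mu-cx\in\cB(\bM_x)$. For all
weights $\beta$ as above, we have $\beta(\mu-cx)\leq-c$. So a multiple of
$\mu-cx$ contracts $\xi$ to $0$, which is impossible since $\bM_x\xi$ is
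closed.

Hence $\cZ(x,\xi)=\cK(x,\xi)\cap\cB(\bM_x)$, and this contains
$\cB(\bC_\omega)$. By \ref{kempf}(b), every rational point of $\cZ(x,\xi)$
lies in $\cB(\bC_\omega)$. These points are dense, so the two sets are
equal.

Now take an apartment through $x$, and a point $y$ in it with
$\beta(y)\geq1$ for all $\beta$ as above. Then $x-y\in\cK(x,\xi)$, so
$(x,x-y)\leq0$ by the claim. Thus $x$ is the point of least norm in the
polyhedron defined by the inequalities $\beta\geq1$. There are only
finitely many such polyhedra.
\end{proof}

\begin{prop} \label{local} Let $x\in\cB$ be rational, let $\xi\in V_x^*$,
and suppose that $g\in G$ fixes $\omega=(x,\xi)$. Then
\[ \chi_c\bigl(\cZ(x,\xi)^g\bigr)=\left\{\begin{array}{cl}\st_\omega(g)&
\quad\mbox{if $\omega$ is critical},\\0&\quad\mbox{otherwise}.
\end{array}\right.\]
\end{prop}

\begin{proof} The critical case follows from Lemma~\ref{polar} and
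\ref{dual}. Suppose that $\omega$ is not critical, so that $x\neq0$, and
write $\cZ=\cZ(x,\xi)$. We first find a non-zero $\mu_0\in\cZ^g$ such that,
in every apartment through $\mu_0$, the point $-\mu_0$ lies outside~$\cZ$.

If $\xi=0$, take $\mu_0=x$. Otherwise $\bM_x\xi$ is not closed, and we take
the point given by \ref{kempf}(a) for
$\bS=\overline{\bM_x\xi}\setminus\bM_x\xi$. It lies in $\cZ$ and is fixed
by~$g$. If $-\mu_0\in\cZ$ in some apartment, then $\xi$ has weight $0$ for
the corresponding representative of $\mu_0$. The limit is then $\xi$ itself
and does not lie in $\bS$, a contradiction.

The set $\cZ^g$ is convex, and by the choice of $\mu_0$ no geodesic from a
non-zero point of $\cZ^g$ to $\mu_0$ passes through~$0$. So
$\cZ^g\setminus\{0\}$ is contractible. Its intersection $\Sigma$ with the
unit sphere is therefore a compact contractible polyhedron. As $\cZ^g$ is
the cone over $\Sigma$, we get $\chi_c(\cZ^g)=1-\chi_c(\Sigma)=0$.
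\end{proof}

\section{On the expansion of a class function} \label{sec4}

For $f\in\CF(G)$ and $\omega\in\Omega$ we define $f_\omega\in\CF(N_\omega)$
by
\[ f_\omega(n):=f(n\,e_\omega)\qquad\mbox{for $n\in N_\omega$}.\]
If $f$ is the character of a module, then $f_\omega$ is the character of
its $\psi_\omega$-eigenspace. The following lemma is a polyhedral form of
Morse theory for the norm.

\begin{lem} \label{morse} Let $\sigma$ be a non-empty relatively open
convex polyhedron in a Euclidean space. For $x\in\overline{\sigma}$, let
$T_x\sigma$ be the set of all $\mu$ such that $x+\varepsilon\mu\in\sigma$
for small $\varepsilon>0$. Then
\[ \chi_c\{\mu\in T_x\sigma\mid(x,\mu)\geq0\}=\left\{\begin{array}{cl}
\chi_c(\sigma)&\quad\mbox{if $x$ has least norm in $\overline{\sigma}$},\\
0&\quad\mbox{otherwise}.\end{array}\right.\]
\end{lem}

\begin{proof} The set $T_x\sigma$ is a relatively open convex cone of
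dimension $d=\dim\sigma$. The point $x$ has least norm precisely when
$(x,\mu)\geq0$ on all of $T_x\sigma$. This settles the first case. In the
second case $(x,\cdot)$ takes a negative value on $T_x\sigma$. The set in
question is then either empty, or the disjoint union of two non-empty
relatively open convex cones, of dimensions $d$ and $d-1$.
\end{proof}

\begin{thm} \label{main} Let $\bG$ be any reductive group over $\F_q$,
connected or not. For every class function $f$ on $G$ we have
\[ Df=\sum_{\omega\in\Omega/G}\Ind_{N_\omega}^G(\st_\omega\cdot f_\omega).\]
\end{thm}

\begin{proof} Fix $g\in G$. We have to show that
\begin{equation*}
(Df)(g)=\sum_{\omega\in\Omega^g}\st_\omega(g)\,f(g\,e_\omega).\tag{a}
\end{equation*}
Cut each cone $Y_\bP^+$ into cells by the hyperplanes $\beta=1$, where
$\beta$ runs over the weights of $\operatorname{Lie}(\bU_\bP)$. There are
finitely many cells, and $g$ permutes them. If $\sigma$ is a $g$-stable
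cell, then $\sigma^g$ is a non-empty relatively open convex rational
polyhedron. The function
\[ \varphi(y):=f(g\,e_{U_{y,>1}})\qquad(y\in\cB^g)\]
is constant on each $\sigma^g$. We shall compute in two ways the integral
\[ J:=\int_{\cB^g}\varphi\,d\chi_c=\sum_\sigma\chi_c(\sigma^g)\,
\varphi(\sigma^g).\]

First we integrate along rays. Let $\bP\neq\bG^\circ$ be normalised by $g$,
and let $y\in(Y_\bP^+)^g$. As a function of $t>0$, the group $U_{ty,>1}$ is
constant on each of finitely many intervals
\[ (0,t_1],\quad(t_1,t_2],\quad\ldots,\quad(t_n,\infty),\]
and it equals $U_\bP$ on the last one. The half-open intervals have
$\chi_c=0$, so the ray contributes $-f(g\,e_{U_\bP})$. The space of rays in
$(Y_\bP^+)^g$ is an open cell of dimension $\dim Y_\bP^g-1$. Hence
$(Y_\bP^+)^g$ contributes $(-1)^{\dim Y_\bP^g}f(g\,e_{U_\bP})$. The same
holds for $\bP=\bG^\circ$, where $\varphi$ is constant. Thus $J=(Df)(g)$.

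Next we apply Lemma~\ref{morse} to each $\sigma^g$. The point of least norm
in its closure is rational. For $x\in\cB^g$, the cones $T_x(\sigma^g)$ form
a partition of $\cB_x^g$. So $J=\sum_xJ_x$, where $x$ runs over the
rational points of $\cB^g$, almost all terms are zero, and
\[ J_x:=\int_{\{\mu\in\cB_x^g\,\mid\,(x,\mu)\geq0\}}
\varphi(x+\varepsilon\mu)\,d\chi_c(\mu).\]
By \ref{filt}(a), we have
\[ J_x=\sum_{\xi\in V_x^*}\chi_c\bigl(\cZ(x,\xi)\cap\cB_x^g\bigr)\,
f(g\,e_{x,\xi}).\]
If $g$ does not fix $\xi$, then $e_{x,\xi}\,g\,e_{x,\xi}=0$. Since $f$ is a
class function, this gives $f(g\,e_{x,\xi})=0$. If $g$ fixes $\xi$, the
coefficient is given by Proposition~\ref{local}. This proves~(a).
\end{proof}

\begin{cor} \label{span} In every characteristic, $R(G)$ is spanned over
$\Z$ by the generalised characters $\Ind_{N_\omega}^G(\st_\omega\cdot\tau)$,
where $\omega\in\Omega$ and $\tau\in\Irr(N_\omega)$ lies over
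$\psi_\omega$. A class function $f$ is determined by the functions
$\st_\omega\cdot f_\omega$, and it is a generalised character if and only
if all of them are.
\end{cor}

\begin{proof} If $f\in R(G)$, then $f_\omega$ is an integral combination of
characters $\tau$ as above. Now use Theorem~\ref{main} and the fact that
$D$ is an involution preserving $R(G)$.
\end{proof}

\begin{exmp} \label{sp4} Let $G=\operatorname{Sp}_4(q)$, with $q$ even or
odd, and let $f$ be the Steinberg character. Apart from $(0,0)$, the
critical pairs are given by non-zero linear forms on long root subgroups,
by non-degenerate binary quadratic forms on the radicals of Siegel
parabolic subgroups, and by regular characters of maximal unipotent
subgroups. We find:
\[\renewcommand{\arraystretch}{1.15}\begin{array}{lccc}\hline
\omega&\mbox{number of pairs}&\st_\omega(1)&f_\omega(1)\\\hline
(0,0)&1&q^4&q^4\\
\mbox{long root}&q^4-1&-q&q^3\\
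\mbox{split form}&\frac12q(q+1)(q^4-1)&-1&q\\
\mbox{non-split form}&\frac12q(q-1)(q^4-1)&1&q\\
\mbox{regular}&(q^2-1)(q^4-1)&1&1\\\hline\end{array}\]
The products along the rows add up to $1=(Df)(1)$, as they should. For even
$q$, the groups $C_\omega$ in the third and fourth rows are orthogonal
groups containing unipotent elements outside $\bC_\omega^\circ$, on which
$\st_\omega$ does not vanish. Terms of this kind are the additional feature
of bad characteristic.
\end{exmp}

\section{Groups in good characteristic} \label{sec5}

From now on we assume that $p$ is good for $\bG^\circ$ and does not divide
$|\bG/\bG^\circ|$. These assumptions pass to $C_\bG(s)$ for semisimple
$s\in G$. (A graph automorphism of order $2$ or $3$ induced by a power of
$s$ forces $p\neq2$ or $p\neq3$, respectively.)

\begin{abs} \label{good} Let $\fg$ be the Lie algebra of the simply
connected cover of the derived subgroup of $\bG^\circ$. An invariant form
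on $\fg$ identifies $\bV_x^*$ with the weight $-1$ space of a
representative of $x$, so we can regard $\xi\in V_x^*$ as a nilpotent
element. We shall use the following known facts; see \cite{Pr}, \cite{Mc},
\cite{CP}, \cite{Ka85}, \cite{SS}.

(a) For rational $x\neq0$, the following are equivalent: $(x,\xi)$ is
critical; $0\notin\overline{\bM_x\xi}$; the cocharacter $-2x$ is associated
with the nilpotent element~$\xi$. Indeed, by the Kirwan--Ness criterion,
the second condition says that $-x$ is optimal for~$\xi$. By Premet's
theorem, associated cocharacters are optimal. This gives the equivalence of
the last two conditions. The elements satisfying them form a single
$\bL_x$-orbit. Their $\bM_x$-orbits all have the same dimension, and so are
closed.

(b) The $G^\circ$-orbits on $\Omega$ correspond bijectively to the
nilpotent $G^\circ$-orbits in $\fg^F$ and hence, by a Springer isomorphism,
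to the unipotent classes of $G^\circ$. The group $\bC_\omega$ is the
reductive part of the centraliser of $\xi$, and
$p\nmid|\bC_\omega/\bC_\omega^\circ|$.

(c) For $\omega=(x,\xi)\in\Omega$, the commutator pairing defined by
$\psi_\omega$ on the abelian group $U_\omega/U_{x,\geq1}$ is
non-degenerate. So there is a unique $\eta_\omega\in\Irr(U_\omega)$ lying
over $\psi_\omega$. The character
$\Gamma_\omega:=\Ind_{U_\omega}^G(\eta_\omega)$ is the generalised
Gelfand--Graev character attached to~$\omega$.
\end{abs}

\begin{lem} \label{cent} Let $s\in G$ be semisimple and $\bH=C_\bG(s)$.
Restriction of $\xi$ to $\bV_x^s$ defines an $H$-equivariant bijection
$\Omega(\bG)^s\rightarrow\Omega(\bH)$, $\omega\mapsto\omega^s$.
\end{lem}

\begin{proof} By Lemma~\ref{fixed}, and since $s$ is semisimple, the
$s$-fixed pairs $(x,\xi)$ for $\bG$ correspond to the pairs $(x,\xi)$
for~$\bH$. Let $x\neq0$ be rational and $\xi\neq0$. The group playing the
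role of $\bM_x$ for $\bH$ is $\bM'=(\bM_x^s)^\circ$. By \ref{good}(a), we
must show that $0\in\overline{\bM_x\xi}$ if and only if
$0\in\overline{\bM'\xi}$. One implication is trivial. For the other, apply
\ref{kempf}(a) with $\bS=\{0\}$. The resulting point $\mu_0$ is fixed by
$s$. By Lemma~\ref{fixed} it is represented by a cocharacter of $\bM'$,
which contracts $\xi$ to~$0$.
\end{proof}

\begin{abs} \label{ext} Let $\omega\in\Omega$ and let $S\subseteq N_\omega$
be a $p'$-subgroup. Then $\eta_\omega$ has a unique extension
$\hat\eta_\omega$ to $SU_\omega$ whose determinant has $p$-power order
\cite[6.28]{Is}. These extensions are compatible with restriction and with
conjugation. So they define an invariant function $\hat\eta_\omega$ on the
set of elements of $N_\omega$ with semisimple image in $C_\omega$. By
Glauberman's theorem \cite[13.6]{Is}, for each semisimple $s\in N_\omega$
there is a sign $\epsilon_\omega(s)$ such that
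\begin{equation*}
\hat\eta_\omega(su)=\epsilon_\omega(s)\,\eta_{\omega^s}(u)\qquad
\mbox{for all $u\in U_\omega^s$}.\tag{a}
\end{equation*}
(The irreducible character of $U_\omega^s$ provided by that theorem lies
over $\psi_{\omega^s}$, so it is $\eta_{\omega^s}$.)

Let $P(C_\omega)$ be the group of generalised characters of $C_\omega$
which vanish on non-semisimple elements. We recall three facts from
\cite[Chap.~2]{Na}. The characters of the projective indecomposable modules
in characteristic $p$ form a $\Z$-basis of $P(C_\omega)$. The inner product
puts $P(C_\omega)$ in perfect duality with $\Z\IBr_p(C_\omega)$. Finally,
$P(C_\omega)$ is spanned by characters induced from nilpotent
$p'$-subgroups.

For a class function $\Phi$ on $C_\omega$ vanishing on non-semisimple
elements, and for $f\in\CF(G)$, we set
\[ I_\omega(\Phi):=\Ind_{N_\omega}^G(\Phi\cdot\hat\eta_\omega),\qquad
W_\omega(f)(a):=f_\omega(a)/\hat\eta_\omega(a)\quad
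\mbox{($a\in C_\omega$ semisimple)}.\]
\end{abs}

\begin{lem} \label{adj} The map $I_\omega$ sends $P(C_\omega)$ into $R(G)$,
the map $W_\omega$ sends $R(G)$ into $\Z\IBr_p(C_\omega)$, and
$\langle f,I_\omega(\Phi)\rangle=\langle W_\omega(f),\Phi\rangle$.
Furthermore,
\[ \Ind_{N_\omega}^G(\st_\omega\cdot f_\omega)=
I_\omega\bigl(\st_\omega\cdot W_\omega(f)\bigr).\]
\end{lem}

\begin{proof} Let $S\subseteq C_\omega$ be a $p'$-subgroup and
$\theta\in\Irr(S)$. Then
\begin{equation*}
I_\omega\bigl(\Ind_S^{C_\omega}(\theta)\bigr)=
\Ind_{SU_\omega}^G(\theta\cdot\hat\eta_\omega)\tag{a}
\end{equation*}
is a character. This proves the first assertion. By Gallagher's theorem
\cite[6.17]{Is}, the irreducible characters of $SU_\omega$ over
$\psi_\omega$ are exactly the $\theta\cdot\hat\eta_\omega$. So the
restriction of $f_\omega$ to $SU_\omega$ equals
$W_\omega(f)\cdot\hat\eta_\omega$. Frobenius reciprocity now gives the
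adjunction, and duality gives the second assertion. The last formula
follows because $\st_\omega$ vanishes on the non-semisimple elements of
$C_\omega$, by \ref{good}(b) and Lemma~\ref{fixed}.
\end{proof}

\begin{thm} \label{basis} Assume that $p$ is good and does not divide
$|\bG/\bG^\circ|$. Then the maps
\[ \bigoplus_{\omega\in\Omega/G}P(C_\omega)
\stackrel{I}{\longrightarrow}R(G)\stackrel{W}{\longrightarrow}
\bigoplus_{\omega\in\Omega/G}\Z\IBr_p(C_\omega)\]
given by the $I_\omega$ and the $W_\omega$ are both isomorphisms. The
inverse of $I$ sends $f$ to $\bigl(\st_\omega\cdot W_\omega(Df)\bigr)_\omega$.
In particular, the $I_\omega(\Phi)$ form a $\Z$-basis of $R(G)$, where
$\omega$ runs over $\Omega/G$ and $\Phi$ over the projective indecomposable
characters of $C_\omega$.
\end{thm}

\begin{proof} Applying Theorem~\ref{main} to $Df$ and using
Lemma~\ref{adj}, we get
\begin{equation*}
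f=\sum_{\omega\in\Omega/G}I_\omega\bigl(\st_\omega\cdot W_\omega(Df)\bigr)
\qquad\mbox{for all $f\in\CF(G)$}.\tag{a}
\end{equation*}
We have $\st_\omega\in P(C_\omega)$, and the product of a projective
character with a Brauer character is projective. So $f\in R(G)$ implies
$\st_\omega\cdot W_\omega(Df)\in P(C_\omega)$. Thus $I$ is surjective.

For injectivity, we regard a family $\Phi=(\Phi_\omega)$ as a $G$-invariant
function on the pairs $(\omega,s)$, where $\omega\in\Omega$ and
$s\in N_\omega$ is semisimple. Let $s\in G$ be semisimple, let
$\bH=C_\bG(s)$, and let $u\in H$ be unipotent. The element $su$ lies in
$N_\omega$ and has semisimple image in $C_\omega$ precisely when $s$ fixes
$\omega$ and $u\in U_\omega^s$. So the formula for induced functions and
\ref{ext}(a) give
\begin{equation*}
I(\Phi)(su)=\sum_{\omega\in\Omega^s}\Phi(\omega,s)\,\epsilon_\omega(s)\,
\eta_{\omega^s}(u),\tag{b}
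\end{equation*}
where $\eta_{\omega^s}$ is extended by zero outside $U_\omega^s$.

Now consider the linear map $c\mapsto\sum_\nu c(\nu)\eta_\nu$ from the
$H^\circ$-invariant functions on $\Omega(\bH)$ to the class functions on
the set of unipotent elements of $H^\circ$. It is surjective, by (a) and
(b) applied to the group $\bH^\circ$ and its identity element. The two
spaces have the same dimension by \ref{good}(b), so the map is injective.
Together with Lemma~\ref{cent} and (b), this shows:
\begin{equation*}
\mbox{if $I(\Phi)(su)=0$ for all unipotent $u\in H$, then
$\Phi(\omega,s)=0$ for all $\omega\in\Omega^s$.}\tag{c}
\end{equation*}
Hence $I$ is injective, and (a) describes its inverse. Finally, $R(G)$ is
self-dual and $W$ is the transpose of $I$. So $W$ is an isomorphism too.
\end{proof}

\begin{cor} \label{kawa} The characters $\Gamma_\omega$, for
$\omega\in\Omega/G$, form a $\Z$-basis of the group of unipotently
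supported generalised characters of $G$. Moreover,
$\langle D\Gamma_\omega,\Gamma_{\omega'}\rangle$ equals
$|C_\omega|/\st_\omega(1)=\pm|C_\omega|_{p'}$ if $\omega$ and $\omega'$ are
conjugate, and $0$ otherwise.
\end{cor}

\begin{proof} Let $I(\Phi)\in R(G)$ be unipotently supported. By (c) in the
above proof, each $\Phi_\omega$ is supported at $1$. So it is an integral
multiple of the regular character $r_\omega$ of $C_\omega$, and
$I_\omega(r_\omega)=\Gamma_\omega$. This proves the first assertion. Next,
the formula for $I^{-1}$ shows that
$\st_{\omega'}\cdot W_{\omega'}(D\Gamma_\omega)$ equals $r_\omega$ if
$\omega'=\omega$, and $0$ if $\omega'$ is not conjugate to $\omega$. Now
evaluate at $1$ and use
$W_{\omega'}(f)(1)=\langle f,\Gamma_{\omega'}\rangle$.
\end{proof}

\section{The character table in good characteristic} \label{sec6}

We keep the assumptions of Section~\ref{sec5}. For computations it is
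better to avoid the projective indecomposable characters. Let us call a
$p'$-subgroup $S\subseteq C_\omega$ \textit{toral} if there is an
$F$-stable maximal torus $\bT$ of $\bC_\omega^\circ$ such that
$T\subseteq S\subseteq N_{C_\omega}(\bT)$. For toral $S$ and a linear
character $\theta$ of $S$, we put
\[ \Gamma_{\omega,S,\theta}:=\Ind_{SU_\omega}^G(\theta\cdot\hat\eta_\omega).\]
The number of pairs $(\omega,S)$ up to conjugacy is bounded in terms of
$\dim\bG$ and $|\bG/\bG^\circ|$, independently of~$q$. For connected $\bG$,
$\omega=(0,0)$ and $S=T$, we obtain $\pm\st_G\cdot R_{\bT,\theta}^\bG$.

\begin{prop} \label{gens} The characters $\Gamma_{\omega,S,\theta}$ span
$R(G)$ over $\Z$. For $g\in G$ we have
\[ \Gamma_{\omega,S,\theta}(g)=\frac1{|S|}\sum_a\theta(a)\,
\epsilon_\omega(a)\,\Gamma_{\omega^a}(u_a).\]
The sum is over those $a\in S$ for which $g$ is $G$-conjugate to $au_a$ for
some unipotent $u_a\in C_G(a)$, and $\Gamma_{\omega^a}$ is the generalised
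Gelfand--Graev character of $C_G(a)$ attached to $\omega^a$.
\end{prop}

\begin{proof} By Theorem~\ref{basis} and formula (a) in the proof of
Lemma~\ref{adj}, it is enough to show that $P(C_\omega)$ is spanned by
characters induced from linear characters of toral subgroups.

Let $E\subseteq C_\omega$ be a nilpotent $p'$-subgroup. Then $E$ normalises
an $F$-stable maximal torus of any $F$-stable connected reductive group
$\bH$ on which it acts compatibly with~$F$. We see this by induction on
$\dim\bH$. It is clear if the action is trivial. Otherwise let $z\neq1$ be
central in the image of $E$ in $\operatorname{Aut}(\bH)$. By induction,
$(\bH^z)^\circ$ has a maximal torus stable under $E$ and $F$, and its
centraliser in $\bH$ is the required torus.

Let $\bT\subseteq\bC_\omega^\circ$ be such a torus. Then $ET$ is a
$p'$-group with abelian normal subgroup $T$ and nilpotent quotient. By
\cite[6.22]{Is}, each of its irreducible characters is induced from a
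linear character of a subgroup containing~$T$. So every character of
$C_\omega$ induced from $E$ is a sum of characters of the required form.
By \ref{ext}, this proves the first assertion.

For the formula, write $g=su$ for the Jordan decomposition. Every
semisimple element of $SU_\omega$ is $U_\omega$-conjugate to a unique
$a\in S$, and $a$ has $|U_\omega:U_\omega^a|$ conjugates under $U_\omega$.
Using \ref{ext}(a), we obtain
\[ \Gamma_{\omega,S,\theta}(su)=\frac1{|S|}\sum_{a\in S}\theta(a)\,
\epsilon_\omega(a)\,\frac1{|U_\omega^a|}\sum_{y\in G,\ y^{-1}sy=a}
\eta_{\omega^a}(y^{-1}uy).\]
If the inner sum is not empty, it equals
$|U_\omega^a|\,\Gamma_{\omega^a}(u_a)$.
\end{proof}

To evaluate this formula, two kinds of information are needed.
\begin{itemize}
\item[{\bf (A1)}] The conjugacy classes of $G$ with their sizes, the toral
subgroups $S\subseteq C_\omega$, and the classes of the pairs
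$(a,\omega^a)$ for $a\in S$.
\item[{\bf (A2)}] The values of the generalised Gelfand--Graev characters
of the groups $C_\bG^\circ(s)^F$, for semisimple $s\in G$.
\end{itemize}

\begin{abs} {\bf On the input}. The information in {\bf (A1)} concerns only
the group structure. The characters in {\bf (A2)} are, by definition,
exponential sums over unipotent subgroups. A formula of Lusztig
\cite[\S7]{Lu92}, extended to small primes by Taylor \cite{Ta}, expresses
them through generalised Green functions and the Gauss sums attached to
cuspidal local systems on Lie algebras. For the generalised Green functions
see, for example, \cite{ShGG}. Inducing from $C_\bG^\circ(a)^F$ to $C_G(a)$
gives $\Gamma_{\omega^a}$.

The signs $\epsilon_\omega(a)$ require no further input. For odd $p$ they
are signs of values of the Weil character, which are given in \cite{Ger}.
For $p=2$ the order of $a$ is odd, and they are determined recursively by
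the congruences $\hat\eta_\omega(a)\equiv\hat\eta_\omega(a^r)\bmod r$, for
primes $r$ dividing that order.
\end{abs}

\begin{thm} \label{table} Assume that $p$ is good and does not divide
$|\bG/\bG^\circ|$. Then $\Irr(G)$ is the set of all integral linear
combinations $f$ of the characters $\Gamma_{\omega,S,\theta}$ such that
$\langle f,f\rangle=1$ and $f(1)>0$. Consequently, the complete character
table of $G$ is obtained from {\bf (A1)} and {\bf (A2)} by a finite
procedure.
\end{thm}

\begin{proof} The first assertion follows from Proposition~\ref{gens}. That
proposition also gives the values of the generators, and hence their inner
products. Integral linear algebra produces a basis of the lattice which
they span. The vectors of norm $1$ in a positive definite lattice can be
enumerated in finitely many steps.
\end{proof}

The theorem covers $\operatorname{Spin}_n^\pm(q)$ for all odd $q$, the
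groups $\operatorname{SL}_n(q)$ and $\operatorname{SU}_n(q)$ for all $q$,
and all isogeny types of the exceptional groups in good characteristic. By
Example~\ref{almost}, it also covers every almost simple group of Lie type
in good characteristic whose socle has index prime to~$p$.

\begin{rem} The search can be confined to a lattice whose rank does not
grow with~$q$. Let $\bG$ be connected and semisimple. By Lusztig's theorem
\cite[\S11.4]{DM20}, the characters in a Lusztig series which is not
quasi-isolated have the form $\pm R_\bL^\bG(\lambda)$, where $\bL$ is a
proper Levi subgroup and $\lambda\in\Irr(L)$. Suppose that these have been
computed inductively, and subtract their contributions from the
$\Gamma_{\omega,S,\theta}$. The resulting functions generate the lattice
spanned by the quasi-isolated series. Its rank is bounded in terms of the
rank of~$\bG$.
\end{rem}

\begin{exmp} Let $G=\operatorname{SL}_2(q)$ with $q$ odd. Besides $(0,0)$,
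there are two classes of critical pairs $\omega_+$, $\omega_-$, each with
$C_\omega=Z(G)$. Theorem~\ref{basis} gives a basis of $R(G)$ with $q+2+2$
elements. Let $\theta$ be a character of $Z=Z(G)$. The difference
$\Gamma_{\omega_+,Z,\theta}-\Gamma_{\omega_-,Z,\theta}$ is supported on the
four classes $zu$ with $z\in Z$ and $u\neq1$ unipotent. Its values there
are $\pm\theta(z)\gamma$, where $\gamma$ is the quadratic Gauss sum, so it
has norm~$2$. These are the two functions not accounted for by the
$R_{\bT,\theta}^\bG$, and they arise already normalised as differences of
two irreducible characters.
\end{exmp}

\begin{thebibliography}{99}

\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle and R. Tange, Closed orbits
and uniform $S$-instability in geometric invariant theory, Trans. Amer.
Math. Soc. 365 (2013), 3643--3673.

\bibitem{Be} R. Bezrukavnikov, Quasi-exceptional sets and equivariant
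coherent sheaves on the nilpotent cone, Represent. Theory 7 (2003), 1--18.

\bibitem{BKV} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, On the depth
$r$ Bernstein projector, Selecta Math. 22 (2016), 2271--2311.

\bibitem{Bo} C. Bonnaf\'e, Sur les caract\`eres des groupes r\'eductifs
finis \`a centre non connexe: applications aux groupes sp\'eciaux
lin\'eaires et unitaires, Ast\'erisque 306 (2006).

\bibitem{BDT} O. Brunat, O. Dudas and J. Taylor, Unitriangular shape of
decomposition matrices of unipotent blocks, Ann. of Math. 192 (2020),
583--663.

\bibitem{CP} M. C. Clarke and A. Premet, The Hesselink stratification of
nullcones and base change, Invent. Math. 191 (2013), 631--669.

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups
over finite fields, Ann. of Math. 103 (1976), 103--161.

\bibitem{DLM} F. Digne, G. I. Lehrer and J. Michel, The space of
unipotently supported class functions on a finite reductive group, J.
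Algebra 260 (2003), 111--137.

\bibitem{DM94} F. Digne and J. Michel, Groupes r\'eductifs non connexes,
Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 345--406.

\bibitem{DM20} F. Digne and J. Michel, Representations of finite groups of
Lie type, 2nd ed., Cambridge Univ. Press, 2020.

\bibitem{Ge21} M. Geck, Generalised Gelfand--Graev representations in bad
characteristic?, Transform. Groups 26 (2021), 305--326.

\bibitem{Ge24} M. Geck, On the character tables of the finite reductive
groups $E_6(q)_{\text{ad}}$ and ${^2\!E}_6(q)_{\text{ad}}$, with an
appendix by J. Hetz, arXiv preprint, 2024.

\bibitem{GH} M. Geck and D. H\'ezard, On the unipotent support of character
sheaves, Osaka J. Math. 45 (2008), 819--831.

\bibitem{GM} M. Geck and G. Malle, The character theory of finite groups of
Lie type: a guided tour, Cambridge Univ. Press, 2020.

\bibitem{Ger} P. G\'erardin, Weil representations associated to finite
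fields, J. Algebra 46 (1977), 54--101.

\bibitem{Het} J. Hetz, The values of unipotent characters at unipotent
elements for groups of type $E_8$ and ${^2\!E}_6$, arXiv:2309.09915.

\bibitem{Is} I. M. Isaacs, Character theory of finite groups, Academic
Press, 1976.

\bibitem{Ka85} N. Kawanaka, Generalized Gelfand--Graev representations and
Ennola duality, Adv. Stud. Pure Math. 6 (1985), 175--206.

\bibitem{Ka87} N. Kawanaka, Shintani lifting and Gelfand--Graev
representations, Proc. Sympos. Pure Math. 47, Part 1 (1987), 147--163.

\bibitem{Ke} G. R. Kempf, Instability in invariant theory, Ann. of Math.
108 (1978), 299--316.

\bibitem{Lu92} G. Lusztig, A unipotent support for irreducible
representations, Adv. Math. 94 (1992), 139--179.

\bibitem{Lu26} G. Lusztig, A survey of character sheaves, arXiv:2606.13545.

\bibitem{Mc} G. J. McNinch, Nilpotent orbits over ground fields of good
characteristic, Math. Ann. 329 (2004), 49--85.

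\bibitem{MS} R. Meyer and M. Solleveld, Resolutions for representations of
reductive $p$-adic groups via their buildings, J. Reine Angew. Math. 647
(2010), 115--150.

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, Mod\`eles de Whittaker
d\'eg\'en\'er\'es pour des groupes $p$-adiques, Math. Z. 196 (1987),
427--452.

\bibitem{MP} A. Moy and G. Prasad, Unrefined minimal $K$-types for $p$-adic
groups, Invent. Math. 116 (1994), 393--408.

\bibitem{Na} G. Navarro, Characters and blocks of finite groups, Cambridge
Univ. Press, 1998.

\bibitem{Pr} A. Premet, Nilpotent orbits in good characteristic and the
Kempf--Rousseau theory, J. Algebra 260 (2003), 338--366.

\bibitem{Ri} R. W. Richardson, Affine coset spaces of reductive algebraic
groups, Bull. London Math. Soc. 9 (1977), 38--41.

\bibitem{Sh95} T. Shoji, Character sheaves and almost characters of
reductive groups, I, II, Adv. Math. 111 (1995), 244--313, 314--354.

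\bibitem{Sh06} T. Shoji, Lusztig's conjecture for finite special linear
groups, Represent. Theory 10 (2006), 164--222.

\bibitem{ShGG} T. Shoji, Generalized Green functions and unipotent classes
for finite reductive groups, I, II, Nagoya Math. J. 184 (2006), 155--198;
188 (2007), 133--170.

\bibitem{SS} T. A. Springer and R. Steinberg, Conjugacy classes, in:
Lecture Notes in Math. 131, Springer, 1970, 167--266.

\bibitem{Ta} J. Taylor, Generalized Gelfand--Graev representations in small
characteristics, Nagoya Math. J. 224 (2016), 93--167.

\bibitem{Wa} J.-L. Waldspurger, Une conjecture de Lusztig pour les groupes
classiques, M\'em. Soc. Math. Fr. 96 (2004).

\end{thebibliography}
\end{document}
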